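# Beyond the simplex bound: interpolation, covering and quantization in high dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the plane, optimal linear interpolation of a convex function is governed by the equilateral triangle. We show that in high dimension the corresponding regular-simplex bound is not attained, even asymptotically. In particular, every covering of $\mathbb R^d$ by congruent balls has density at least $(e^{-1}-o(1))d$. This improves the bound $(e^{-3/2}+o(1))d$ proved by Coxeter, Few and Rogers in 1959.

We also solve the partial covering problem of Erdős, Few and Rogers as $d\to\infty$: congruent balls of density $\lambda$ cover at most a proportion $1-e^{-\lambda}+o(1)$ of space. The same holds for small spherical caps, as conjectured by Hoehner and Kur. Consequently, Zador's random-coding bound for quantization is sharp to second order.

## 1. Introduction

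Babenko, Babenko and Skorokhodov [1] found the exact asymptotics of the optimal $L_p$-error of linear spline interpolation for $C^2$ functions of two variables with positive Hessian. The problem reduces to $q(x)=|x|^2$. It can be solved because the best triangle is equilateral and tiles the plane. As they note, the constants in higher dimensions are implicit. This paper concerns those constants.

Let $\kappa_d$ be the volume of the unit ball in $\mathbb R^d$. There are three classical constants.

* The least density $\theta_d$ of a covering of $\mathbb R^d$ by congruent balls governs the uniform error.
* The Delone number $\mathrm{del}_d$ is the limit of $N^{2/d}$ times the least $L_1$-error of linear interpolation of $q$ on a triangulation of $[0,1]^d$ with $N$ vertices.
* The number $\mathrm{div}_d=Q_{d,2}$ governs approximation of $q$ by a maximum of $N$ tangent planes. Here
$$Q_{d,r}=\lim_{N\to\infty}N^{r/d}\inf_{|X|=N}\int_{[0,1]^d}\operatorname{dist}(x,X)^r\,dx$$
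is the quantization coefficient.

Put $\mathcal D_d=\kappa_d\,\mathrm{del}_d^{d/2}$ and $\mathcal V_d=\kappa_d\,\mathrm{div}_d^{d/2}$. These constants are universal [8]. For a $C^2$ convex body in $\mathbb R^{d+1}$ with Gauss curvature $K>0$, the number of vertices that an inscribed polytope needs for volume error $\varepsilon\to0$ is asymptotic to
$$\mathcal D_d\,\kappa_d^{-1}(2\varepsilon)^{-d/2}\Big(\int K^{1/(d+2)}\Big)^{(d+2)/2}.$$
For facets of circumscribed polytopes, $\mathcal V_d$ replaces $\mathcal D_d$. For Hausdorff error, the number of vertices is asymptotic to $\theta_d\kappa_d^{-1}(2\varepsilon)^{-d/2}\int K^{1/2}$.

### Previous and new bounds

The table lists the best previous bounds known to me. Factors $1+o(1)$ as $d\to\infty$ are omitted, and $\gamma$ is Euler's constant.

| Quantity | Previous lower bound | This paper | Known upper bound |
|---|---|---|---|
| $\theta_d$ | $e^{-3/2}d$ [3] | $e^{-1}d$ | $\frac12d\log d$ [4] |
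| $\mathcal D_d$ | $e^{-1}$ [12] | $e^{-3/2}d$ | $e^{-1}d$ [12] |
| $\mathcal V_d$ | $e^{-1}$ [19] | $e^{-\gamma}$ | $e^{-\gamma}$ [19] |
| Least proportion left uncovered by congruent balls of density 1 | $0.076$ [5] | $e^{-1}$ | $e^{-1}$ (random) |

The Coxeter–Few–Rogers bound [3] is the density that a tiling by regular simplices would give. It is still listed as the best known bound in [2]. The recent lower bounds of order $d\log d$ in [11, 16] concern specially constructed convex bodies, not the ball. Approximation by polytopes in arbitrary position involves different constants; see [6].

The last row is the problem of Erdős, Few and Rogers [5]. Hoehner and Kur [9, Conjecture 4.2] conjectured that random partial coverings of the sphere are asymptotically optimal. They proved this for antipodal families of $N$ caps with $N\to\infty$ and $\log N=o(\sqrt d)$ [10].

### Results

Let $\mathcal T$ be a finite family of nondegenerate $d$-simplices with disjoint interiors and union $A$. Let $u(\mathcal T)$ be the mean over $A$ of the error of linear interpolation of $q$ at the vertices of each simplex.

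**Theorem 1.** Let $\varepsilon>0$, $d\ge d_0(\varepsilon)$ and $N\ge N_0(d)$. Suppose that $\mathcal T$ has $N$ vertices and that $A$ fills at least half of a cube containing it. Then
$$\frac{\kappa_dN}{|A|}\,u(\mathcal T)^{d/2}\ge(e^{-3/2}-\varepsilon)\,d .$$
Consequently,
$$\mathcal D_d\ge(e^{-3/2}-o(1))\,d\qquad\text{and}\qquad\theta_d\ge(e^{-1}-o(1))\,d .$$

A tiling by regular simplices would give $\mathcal D_d\sim e^{-2}d$. So every mesh needs asymptotically at least $\sqrt e$ times as many vertices as the planar theory suggests, and random meshes are within a further factor $\sqrt e$ of optimal. By Hölder's inequality the first bound also holds for the $L_p$-mean error, $p\ge1$.

**Theorem 2.** For all $\lambda,\varepsilon>0$ there are $d_0$ and $p_0>0$ such that the following hold for $d\ge d_0$ and every $N$.

(a) If $Q\subset\mathbb R^d$ is a cube, then $N$ congruent balls of total volume at most $\lambda|Q|$ leave a proportion at least $e^{-\lambda}-\varepsilon$ of $Q$ uncovered.

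(b) If $p\le p_0$ and $Np\le\lambda$, then $N$ caps of normalized measure $p$ on $S^d$ leave measure at least $e^{-\lambda}-\varepsilon$ uncovered.

Independent random centres show that $e^{-\lambda}$ is best possible. Letting the cube grow extends (a) to infinite arrangements of density $\lambda$.

Zador [19] (see also [7]) proved
$$\frac d{d+r}\le\kappa_d^{r/d}Q_{d,r}\le\Gamma\Big(1+\frac rd\Big).$$
The two sides differ at order $1/d$. We show that the upper bound is the correct one.

**Corollary 3.** For every fixed $r>0$,
$$\kappa_d^{r/d}Q_{d,r}=1-\frac{\gamma r}{d}+o\Big(\frac1d\Big).$$
In particular, $\mathcal V_d\to e^{-\gamma}$.

The order of $\theta_d$ and the exact asymptotics of $\mathcal D_d$ remain open. No attempt is made to optimize $d_0$.

Theorem 1 is proved in Sections 2–4. We observe a random point through Gaussian noise and then reveal random vertices of the simplex containing it. If the simplices were too regular, the conditional entropy of the next vertex would decrease so fast that it became negative. Revealing samples to control mutual information is the "pinning" idea of [14, 17]. The solid-angle count in Section 4 goes back to [3]. Section 5, which proves Theorem 2 and Corollary 3, can be read independently.

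## 2. Two entropy lemmas

Throughout Sections 2–4, $d$ is large, $n=d+1$, and $A\subset Q$ with $|A|\ge|Q|/2$. We rescale so that
$$\kappa_dN=n|A|. \tag{1}$$
We choose $N_0(d)$ so large that the side $S$ of the cube $Q$ is then at least $25d^2$. All $O(\cdot)$ and $o(\cdot)$ terms are uniform in $\mathcal T$.

Write $H$ for Shannon entropy and $h$ for differential entropy. A random vector $y\in\mathbb R^d$ satisfies $h(y)\le g(\mathbb E|y|^2)$, where
$$g(t)=\frac d2\log\frac{2\pi et}{d}.$$
By (1) and Stirling's formula,
$$\log(N/|Q|)+g(1)\le2\log d. \tag{2}$$

**Lemma 4.** Let $B$ be a set of positive volume within distance 2 of $Q$, and put $\Delta=\log(|Q|/|B|)$. Let $x$ be uniform in $B$ and let $v$ be a random vertex of $\mathcal T$. Let $z=x+\xi$, where $\xi$ is a centred isotropic Gaussian vector independent of $(x,v)$, with $\mathbb E|\xi|^2=\sigma^2\le1$. Then
$$H(v\mid z)\le\frac d2\log\big(\mathbb E|v-x|^2+\sigma^2\big)+\Delta+2\log d. \tag{3}$$
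Moreover, if a random variable $V$ takes finitely many values and $\hat x$ is a function of $(z,V)$, then
$$\frac d2\log\frac{\mathbb E|x-\hat x|^2}{\sigma^2}\ge-H(V\mid z)-\Delta-1. \tag{4}$$

*Proof.* We have $H(v\mid z)=H(v)+h(z\mid v)-h(z)$. Here $H(v)\le\log N$, $h(z\mid v)\le g(\mathbb E|z-v|^2)$ and $h(z)\ge h(x)=\log|B|$. With (2), this gives (3).

Take $Q=[0,S]^d$. Compare each coordinate $z_k$ with the density proportional to $\exp(-\operatorname{dist}(t,[0,S])/\sqrt S)$. This gives
$$h(z_k)\le\log(S+2\sqrt S)+3/\sqrt S\le\log S+1/d.$$
Hence $h(z)\le\log|Q|+1$, and
$$h(x\mid z)=h(x)+h(\xi)-h(z)\ge g(\sigma^2)-\Delta-1.$$
Now (4) follows from
$$h(x\mid z)-H(V\mid z)\le h(x\mid z,V)\le g(\mathbb E|x-\hat x|^2).\qquad\square$$

Set
$$\alpha=d^{-1/3},\qquad\delta=d^{-1/8},\qquad\rho=1+3\alpha.$$
Call $x\in\mathbb R^d$ *obtuse* if there are vertices $v,w$ of $\mathcal T$, both within distance $\rho$ of $x$, with $\langle v-x,w-x\rangle\le-\delta\rho^2$.

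**Lemma 5.** The obtuse points have total volume at most $e^{-\sqrt d}|Q|$.

*Proof.* Let $B$ be the set of obtuse points, and assume $|B|>0$. Choose a witnessing pair $V=(v,w)$ measurably for each $x\in B$. Apply Lemma 4 with $\sigma^2=\delta\rho^2$. By (3),
$$H(V\mid z)\le d\log\big(\rho^2(1+\delta)\big)+2\Delta+4\log d.$$
The midpoint $y=(v+w)/2$ satisfies $|y-x|^2\le a:=\rho^2(1-\delta)/2$. Thus $\hat x=(az+\sigma^2y)/(a+\sigma^2)$ satisfies
$$\mathbb E|x-\hat x|^2\le\frac{a\sigma^2}{a+\sigma^2}=\sigma^2\,\frac{1-\delta}{1+\delta}.$$
Inequality (4) now gives
$$3\Delta\ge-\frac d2\log(1-\delta^2)-2d\log\rho-4\log d-1\ge\frac12d^{3/4}-O(d^{2/3}).\qquad\square$$

## 3. Nearly regular simplices cannot fill space

For a simplex $T$ with centroid $m$ and vertices $m+b_0,\dots,m+b_d$, put
$$s^2=\frac1n\sum_i|b_i|^2,\qquad G_{ij}=\langle b_i,b_j\rangle.$$
The barycentric coordinates of a uniform point in a simplex with $k$ vertices have second moments $(1+\mathbf 1_{i=j})/(k(k+1))$. Hence, for $x$ uniform in $T$,
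$$\mathbb E|x-m|^2=\frac{s^2}{d+2},\qquad\text{and the mean interpolation error on }T\text{ is }\frac{d+1}{d+2}\,s^2. \tag{5}$$
The *core* of $T$ is the set of $x\in T$ with $|x-m|\le2/\sqrt d$. If $s^2\le2$, the core has volume at least $|T|/2$, by Markov's inequality.

In a regular simplex with $s=1$, the off-diagonal entries satisfy $G_{ij}^2=d^{-2}$. For independent random unit vectors the mean square is $1/d$. The next proposition says that the random value cannot be beaten on a positive proportion of space.

**Proposition 6.** Fix $\beta,C>0$ and $0<\nu<1$. Call $T\in\mathcal T$ *nearly regular* if $s^2\le2$ and there is a set $I$ of at least $n/2$ indices with
$$\max_{i\in I}|b_i|\le1+\alpha,\qquad\frac1{|I|}\sum_{i\in I}|b_i|^2\le1+\frac Cd,\qquad\Big|\frac1{|I|}\sum_{i\in I}b_i\Big|\le\frac1{\sqrt d}, \tag{6}$$
$$\frac1{|I|^2}\sum_{i,j\in I,\ i\ne j}G_{ij}^2\le\frac\nu d. \tag{7}$$
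For large $d$, the nearly regular simplices have total volume less than $\beta|Q|$.

*Proof.* Suppose not. Fix a set $I$ for each nearly regular simplex, and let $B$ be the union of their cores. Then $\Delta=O(1)$.

Let $x$ be uniform in $B$, and let $T$, $m$, $I$ refer to the simplex containing $x$. Given $x$, let $v_1,v_2,\dots$ be independent and uniform among the vertices indexed by $I$. Their conditional mean $\bar v$ satisfies $|\bar v-x|\le3/\sqrt d$.

Put $L=\log^2d$ and $\sigma^2=L/d$. Let $z=x+\xi$ as in Lemma 4, with $\xi$ independent of everything else. For $j\ge0$, let $\mathcal F_j$ be generated by $z,v_1,\dots,v_j$, and set
$$H_j=H(v_{j+1}\mid\mathcal F_j),\qquad\mu_j=\mathbb E[v_{j+1}\mid\mathcal F_j]=\mathbb E[\bar v\mid\mathcal F_j],\qquad M_j=\mathbb E|\bar v-\mu_j|^2.$$
All estimates below are uniform in $j$. Since $z-\mu_j=\mathbb E[z-\bar v\mid\mathcal F_j]$, for each fixed $p\ge1$ we have
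$$\|z-m\|_{L^p}+\|z-\bar v\|_{L^p}+\|z-\mu_j\|_{L^p}=O(\sigma). \tag{8}$$
In particular, $M_j=O(L/d)$.

**Step 1: the initial entropy and the remaining variance.** By (6), $\mathbb E|v_1-x|^2\le1+O(1/d)$. So (3) gives
$$H_0\le\frac L2+O(\log d)=\Big(\frac12+o(1)\Big)L. \tag{9}$$
Put $S_j=\frac2d\sum_{k<j}H_k$. Apply (4) with $V=(v_1,\dots,v_j)$ and $\hat x=\mu_j$, and use the chain rule. This gives $\mathbb E|x-\mu_j|^2\ge\sigma^2e^{-S_j-O(1/d)}$. Since $|\bar v-x|=o(\sigma)$,
$$M_j\ge\sigma^2\big(e^{-S_j}-o(1)\big). \tag{10}$$

**Step 2: the entropy decrement.** We claim that
$$H_j-H_{j+1}\ge\frac{dM_j^2}{2\nu}-o\Big(\frac{L^2}d\Big). \tag{11}$$

Write $v=v_{j+1}$ and $w=v_{j+2}$. Let $w'$ be a conditionally independent copy of $v$ given $\mathcal F_j$. By exchangeability, $H_j-H_{j+1}$ is the mutual information of $v$ and $w$ given $\mathcal F_j$. This is the relative entropy of the law of $(z,v_1,\dots,v_j,v,w)$ with respect to the law of $(z,v_1,\dots,v_j,v,w')$. Put
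$$Y=\langle v-\mu_j,w-\mu_j\rangle,\qquad Y'=\langle v-\mu_j,w'-\mu_j\rangle.$$
Then $\mathbb EY=M_j$ and $\mathbb EY'=0$.

We first bound the lower tail of $Y'$. With probability $1-O(d^{-10})$, the following all hold.

* The point $z$ is not obtuse. This follows from Lemma 5, because $z$ has density at most $1/|B|$.
* We have $|z-\mu_j|\le\alpha$ and $|v-z|\le\rho$. This follows from (6) and from (8) with a large fixed $p$.
* We have $|w'-z|\le\rho$, because $(z,w')$ has the same law as $(z,v)$.

On this event $Y'\ge-\delta\rho^2-O(\alpha)\ge-2\delta$. Also $\mathbb EY'^2\le\mathbb E|v-\mu_j|^4=O(1)$. Writing $y_*=\max(y,-2\delta)$, we get from Cauchy–Schwarz that
$$\mathbb EY'_*=O(d^{-5}). \tag{12}$$

Next we estimate $Y$. On $\{v=w\}$ we have $Y\ge0$, and $\mathbb E[Y;\,v=w]=O(1/d)$. If instead $v=m+b_i$ and $w=m+b_k$ with $i\ne k$, then
$$Y=G_{ik}+\langle b_i+b_k,\,m-\mu_j\rangle+|m-\mu_j|^2.$$
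Given $x$ and $\mathcal F_j$, the indices $i,k$ are independent and uniform in $I$. By (6) and (7), the Gram matrix of $(b_i)_{i\in I}$ has Hilbert–Schmidt norm $O(\sqrt d)$, hence operator norm $O(\sqrt d)$. So (8) gives
$$\mathbb E\langle b_i,m-\mu_j\rangle^2=O(d^{-1/2}\sigma^2)=o(1/d),\qquad\mathbb E|m-\mu_j|^4=O(\sigma^4)=o(1/d).$$
With (7), this yields
$$\mathbb E[Y^2;\,v\ne w]\le\frac{\nu+o(1)}d. \tag{13}$$

Take $\tau=dM_j/\nu=O(L)$, so that $\tau\delta=o(1)$. The variational inequality for relative entropy gives
$$H_j-H_{j+1}\ge\mathbb E\log(1+\tau Y_*)-\log\mathbb E(1+\tau Y'_*).$$
The last term is negligible by (12). In the first term, discard the nonnegative contribution of $\{v=w\}$. On the rest, use
$$\log(1+t)\ge t-(\tfrac12+o(1))t^2\qquad(t\ge-2\tau\delta),$$
together with $Y_*\ge Y$ and $Y_*^2\le Y^2$. By (13),
$$H_j-H_{j+1}\ge\tau M_j-\frac{\nu\tau^2}{2d}-o\Big(\frac{L^2}d\Big),$$
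which is (11).

**Step 3: the contradiction.** Put $a_j=2H_j/L\ge0$ and $r_j=\nu^{-1/2}e^{-S_j}$. By (10), (11) and the definition of $S_j$,
$$a_{j+1}\le a_j-\sigma^2\big(r_j^2-o(1)\big),\qquad r_{j+1}=r_je^{-\sigma^2a_j}\ge r_j-\sigma^2a_jr_j.$$
Let $c=(\nu^{-1/2}-1)/2>0$. By (9), $r_0-a_0\ge c$. If $r_j-a_j\ge c$, then $r_j\ge c$, and
$$(r_{j+1}-a_{j+1})-(r_j-a_j)\ge\sigma^2\big(r_j(r_j-a_j)-o(1)\big)\ge0.$$
By induction, $r_j\ge c$ for all $j$. Hence $a_{j+1}\le a_j-\sigma^2c^2/2$ for all $j$, which contradicts $a_j\ge0$. $\square$

## 4. Proof of Theorem 1

### Solid angles

Fix a simplex $T$ and a vertex index $i$, and let $e_j=b_j-b_i$ for $j\ne i$. Let $y$ be uniform in $\operatorname{conv}\{e_j:j\neq i\}$, and define
$$W_i=\mathbb E|y|^2,\qquad\Omega_i=\mathbb E|y|^{-d}.$$
The barycentric moments give
$$W_i=\frac{|\sum_je_j|^2+\sum_j|e_j|^2}{dn}=\frac{(d+2)|b_i|^2+s^2}d,\qquad\frac1n\sum_iW_i=\frac{d+3}d\,s^2. \tag{14}$$
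Let $\omega_i$ be the solid angle of $T$ at vertex $i$, as a fraction of the full angle. Radial projection of the opposite facet onto the unit sphere gives
$$\Omega_i=\kappa_d\,\omega_i/|T|. \tag{15}$$
Set
$$\eta_i=\frac d2(W_i-1),\qquad D_i=\log\Omega_i+\frac d2\log W_i.$$
Jensen's inequality gives $D_i\ge0$. Since $\log W_i\le W_i-1$, we also have $\Omega_i\ge e^{D_i-\eta_i}$.

Now choose $T\in\mathcal T$ with probability $|T|/|A|$, and choose $i$ uniformly. The solid angles at any one vertex sum to at most 1. So (1) and (15) give $\mathbb E\Omega_i\le1$, and therefore $\mathbb Ee^{D_i-\eta_i}\le1$. By Jensen's inequality and the bound $|\eta|\le\eta+2e^{-\eta}$,
$$\mathbb ED_i\le\mathbb E\eta_i,\qquad\mathbb E|\eta_i|\le\mathbb E\eta_i+2. \tag{16}$$
The resulting inequality $\mathbb E\eta_i\ge0$ is asymptotically the classical simplex bound. We prove that
$$\mathbb E\eta_i\ge\tfrac12-o(1). \tag{17}$$

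### Selecting simplices

Suppose that $\mathbb E\eta_i\le\nu_0/2$ for some fixed $\nu_0\in(0,1)$ and arbitrarily large $d$. Fix $\nu_0<\nu_1<\nu<1$. By (16) and Markov's inequality, there are constants $K,\beta>0$ such that the simplices satisfying
$$\frac1n\sum_iD_i\le\frac{\nu_1}2,\qquad\frac1n\sum_i|\eta_i|\le K \tag{18}$$
have total volume at least $2\beta|Q|$.

For such a simplex let $I=\{i:|\eta_i|\le d^{2/3}\}$. Only $O(d^{1/3})$ indices lie outside $I$. By (14), every index satisfies
$$|b_i|\le\sqrt{W_i}\le1+\eta_i/d.$$
Since $\sum_ib_i=0$, we get
$$\Big|\sum_{i\in I}b_i\Big|\le\sum_{i\notin I}|b_i|=O(d^{1/3}). \tag{19}$$
Thus $s^2\le2$, and (6) holds with $C=4K$.

Suppose that $G_{ij}<-2\delta$ for some $i,j\in I$. Then every point in the core of $T$ is obtuse. By Lemma 5, such simplices have total volume $o(|Q|)$, and we discard them. The remaining simplices have total volume at least $\beta|Q|$. We show that they satisfy (7), contradicting Proposition 6.

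### Stretching the edges

Fix a remaining simplex and $i\in I$. Put
$$R_i=\sum_{j\in I\setminus\{i\}}G_{ij}^2.$$
Let $\Lambda$ be the operator norm of $(G_{jk})_{j,k\in I}$. Bounding it by the trace gives $\Lambda\le(1+o(1))n$. Let $\bar G$ be the average of $G_{ij}$ over $j\in I\setminus\{i\}$. By (19), $\bar G=O(d^{-2/3})$.

For $c\in\{\frac12,1\}$, put $t_j=c(G_{ij}-\bar G)$ if $j\in I\setminus\{i\}$, and $t_j=0$ otherwise. Then
$$\sum_jt_j=0,\qquad t_j\ge-o(1),\qquad\sum_jt_j^2=c^2R_i+o(1),\qquad\sum_jt_jG_{ij}=cR_i+o(1).$$
Replace each edge $e_j$ by $(1+t_j)e_j$, and let $\widetilde W$ be the new value of $W_i$. The solid angle is unchanged, and the volume is multiplied by $\prod_j(1+t_j)$. So (15) and Jensen's inequality give $\Omega_i\ge\widetilde W^{-d/2}\prod_j(1+t_j)$. Hence
$$D_i\ge\sum_j\log(1+t_j)-\frac d2\cdot\frac{\widetilde W-W_i}{W_i}.$$

The sum of logarithms is at least $-(\frac12+o(1))\sum_jt_j^2$. Since $\sum_je_j=-nb_i$ and $\sum_jt_je_j=\sum_jt_jb_j$, the first formula in (14) gives
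$$dn(\widetilde W-W_i)=-2n\sum_jt_jG_{ij}+\Big|\sum_jt_jb_j\Big|^2+\sum_j(2t_j+t_j^2)|e_j|^2.$$
The middle term is at most $\Lambda\sum_jt_j^2$. The last term is $O(\sqrt d\,(1+R_i))$, because $|e_j|^2\le5$ for $j\in I$. Also $W_i=1+o(1)$. Therefore
$$D_i\ge\Big(c-\frac{c^2}2-\frac{c^2\Lambda}{2n}-o(1)\Big)R_i-o(1). \tag{20}$$

First take $c=\frac12$. The coefficient in (20) is then at least $\frac14-o(1)$. By (18), $\sum_{i\in I}R_i=O(d)$. Bounding $\Lambda$ by the Hilbert–Schmidt norm now gives $\Lambda=O(\sqrt d)$.

Next take $c=1$. The coefficient is then $\frac12-o(1)$, so (18) gives
$$\sum_{i\in I}R_i\le(\nu_1+o(1))n.$$
Since $|I|\sim d$, this implies (7). The contradiction proves (17).

### Conclusion

By (5), (14) and (17),
$$u(\mathcal T)=\frac{d(d+1)}{(d+2)(d+3)}\Big(1+\frac{2\,\mathbb E\eta_i}d\Big)\ge1-\frac{3+o(1)}d.$$
With (1), this is the first assertion of Theorem 1, which is invariant under scaling. The bound for $\mathcal D_d$ follows.

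For $\theta_d$ it suffices to consider periodic coverings [18]. Take a periodic covering of density $\theta$ by unit balls, and a Delone triangulation of its centres. Cells that are not simplices are subdivided without new vertices. The open circumball of each simplex contains no centre, so its radius is at most 1. In particular, $s^2\le1$.

Let $\mathcal T$ consist of the simplices inside a large cube. By (5), $u(\mathcal T)\le(d+1)/(d+2)$. As the cube grows, $\kappa_dN/|A|\to\theta$. Hence
$$\theta\ge\Big(\frac{d+2}{d+1}\Big)^{d/2}(e^{-3/2}-o(1))\,d=(e^{-1}-o(1))\,d.\qquad\square$$

## 5. Partial coverings and quantization

Let $\varphi$ and $\Phi$ be the standard normal density and distribution function, and let $\bar\Phi=1-\Phi$. In this section $g$ is a standard Gaussian vector in $\mathbb R^d$.

Hoehner and Kur [10] used Šidák's inequality, which requires symmetry. We use the following one-sided substitute. It is close to the centred correlation inequalities of Milman, Nakamura and Tsuji [13], and the same centred truncated exponentials appear in Mulgund's work [15]. We give a direct proof.

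**Lemma 7.** For finitely many unit vectors $u_i$ and real numbers $s_i$,
$$\mathbb P\Big(\langle g,u_i\rangle\le s_i+\frac{\varphi(s_i)}{\Phi(s_i)}\text{ for all }i\Big)\ge\prod_i\Phi(s_i).$$

*Proof.* For a convex set $K$ with $0$ in its interior, let
$$Z(K)=\min_{a\in\mathbb R^d}\mathbb E\big[e^{\langle a,g\rangle}\mathbf 1_K(g)\big].$$
The minimum exists because the function is coercive. We have $Z(\mathbb R^d)=1$ and $Z(K)\le\mathbb P(g\in K)$.

Fix a unit vector $u$ and $s\in\mathbb R$. Put $b=\varphi(s)/\Phi(s)$ and $t=s+b$; note that $t>0$. Let $K'=K\cap\{\langle\cdot,u\rangle\le t\}$. By induction it suffices to prove that $Z(K')\ge\Phi(s)Z(K)$.

Let $a$ be the minimizer for $K'$, and put
$$f(y)=\mathbb E\big[e^{\langle a,g\rangle}\mathbf 1_K(g)\,\big|\,\langle g,u\rangle=y\big].$$
By Prékopa's theorem, $f$ is log-concave. Minimality of $a$ gives $\int_{-\infty}^tyf(y)\varphi(y)\,dy=0$. By the choice of $b$, also $\int_{-\infty}^tye^{by}\varphi(y)\,dy=0$. So we can choose $c>0$ such that $F(y)=f(y)-ce^{by}$ satisfies
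$$\int_{-\infty}^tF\varphi=\int_{-\infty}^tyF\varphi=0. \tag{21}$$

We claim that $F\le0$ on $(t,\infty)$. The set $\{F>0\}$ is an interval, by log-concavity. Suppose that it contains a point $y_1>t$. By (21) it is bounded below. Hence, for some $y_0\le t$, we have $(y-y_0)F(y)\ge0$ on $(-\infty,t)$. Then (21) forces $F=0$ almost everywhere on $(-\infty,t)$. Concavity of $\log f$ now gives $F(y_1)\le0$, a contradiction.

It follows that
$$Z(K)\le\int_{\mathbb R}f\varphi\le ce^{b^2/2},\qquad Z(K')=\int_{-\infty}^tf\varphi=ce^{b^2/2}\Phi(s).\qquad\square$$

**Lemma 8.** Let $d\to\infty$ and $t\to\infty$ with $t\le d^{1/10}$. Consider finitely many caps
$$\{w\in S^{d-1}:\sqrt d\,\langle w,u_i\rangle\ge t_i\},\qquad t/2\le t_i\le2t,$$
with normalized measures $p_i$. They leave measure at least $\exp(-\sum_ip_i)-o(1)$ uncovered, uniformly in the family.

*Proof.* Put $w=g/|g|$ and $\alpha=d^{-1/3}$. For an absolute constant $c>0$, the event $\big||g|/\sqrt d-1\big|\le\alpha$ fails with probability at most $2e^{-cd^{1/3}}$.

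Let $s_i=(1-\alpha)t_i-t^{-2}$. For large $t$ we have $\varphi(s_i)/\Phi(s_i)<t^{-2}$. By Lemma 7, the uncovered measure is at least $\prod_i\Phi(s_i)-o(1)$.

On the other hand,
$$p_i\ge\bar\Phi((1+\alpha)t_i)-2e^{-cd^{1/3}}=(1-o(1))\,\bar\Phi(s_i),$$
because $t^2=o(d^{1/3})$ and $t\,\big((1+\alpha)t_i-s_i\big)\to0$. Thus
$$\prod_i\Phi(s_i)\ge\exp\Big(-(1+o(1))\sum_ip_i\Big).$$
Finally, $e^{-(1+\epsilon)y}\ge e^{-y}-\epsilon$ for all $y,\epsilon\ge0$. $\square$

### Proof of Theorem 2

We restrict the arrangement to a small random sphere, on which Lemma 8 applies however large $N$ is.

Argue along a sequence with $d\to\infty$ and, in case (b), $p\to0$. In case (a), extend the arrangement periodically with fundamental domain $Q$; this only enlarges the covered set. In both cases write $B_v$ for the ball or cap with centre $v$.

Let $z$ be uniform in $Q$ or in $S^d$. Let $x$ be at distance $s$ from $z$ in a uniform direction $w\in S^{d-1}$, using geodesic distance in case (b). The pair $(x,z)$ is exchangeable, modulo periods in case (a). Given $z$, the event $x\in B_v$ has the form
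$$\sqrt d\,\langle w,u_v(z)\rangle\ge t_v(z).$$
Denote its conditional probability by $p_v(z)$. Then $\mathbb E\sum_vp_v(z)\le\lambda$.

We shall choose $s$ and $t\le d^{1/10}$, with $t\to\infty$, such that the following holds.

$(*)$ If $x$ is uniform in $B_v$ and $z$ is uniform at distance $s$ from $x$, then $t_v(z)/t\to1$ in probability.

Assume $(*)$, and call $v$ *regular at $z$* if $t/2\le t_v(z)\le2t$. The expected number of $v$ that are not regular at $z$ and satisfy $x\in B_v$ is $o(1)$. Apply Lemma 8 to the regular $v$, conditionally on $z$, and then use Jensen's inequality:
$$\mathbb P(x\text{ is uncovered})\ge\mathbb E\exp\Big(-\sum_vp_v(z)\Big)-o(1)\ge e^{-\lambda}-o(1).$$
It remains to verify $(*)$. We write $O_P$ and $o_P$ for orders in probability.

*Case (a).* Scale the balls to radius 1, and take $t=d^{1/10}$ and $s=t/\sqrt d$. With $r=|z-v|$,
$$t_v(z)=\sqrt d\;\frac{r^2+s^2-1}{2sr}.$$
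For $x$ uniform in $B_v$ we have $|x-v|^2=1+O_P(1/d)$. Hence
$$r^2=1+s^2+O_P\big(1/d+s/\sqrt d\big)=1+s^2(1+o_P(1)),$$
and $(*)$ follows.

*Case (b).* Let $\psi$ be the angular radius of the caps and put $a=\cos\psi$. Since $p\to0$, we have $a\sqrt d\to\infty$. Choose $t$ and $s\in(0,\pi/2)$ by
$$t=\min\big(d^{1/10},(a\sqrt d)^{1/2}\big),\qquad\sin s=\frac{t\sin\psi}{a\sqrt d}.$$
With $b=\langle z,v\rangle$,
$$t_v(z)=\sqrt d\;\frac{a-b\cos s}{\sin s\,\sqrt{1-b^2}}.$$

Put $\ell=\sin^2\psi/(ad)$, so that $a\sin^2s=t^2\ell$. For $x$ uniform in $B_v$, the variable $y=\langle x,v\rangle$ has density proportional to $(1-y^2)^{(d-2)/2}$ on $[a,1]$. The logarithmic derivative of this density is at most $-(d-2)a/\sin^2\psi$. Therefore $y=a+O_P(\ell)$, and
$$b=y\cos s+O_P\big(\sin s\,\sin\psi/\sqrt d\big)=a\cos s+O_P(t\ell).$$
It follows that
$$a-b\cos s=a\sin^2s\,(1+o_P(1)).$$
Also $b-a=O_P(t^2\ell)$. Both $at^2\ell$ and $t^4\ell^2$ are $o(\sin^2\psi)$, so
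$$1-b^2=\sin^2\psi\,(1+o_P(1)).$$
Substituting into the formula for $t_v(z)$ proves $(*)$. $\square$

### Proof of Corollary 3

Let $|X|=N$, let $x$ be uniform in $[0,1]^d$, and put $V=N\kappa_d\operatorname{dist}(x,X)^d$. The union bound gives $\mathbb P(V\le\lambda)\le\lambda$. For each fixed $\lambda$, Theorem 2(a) gives $\mathbb P(V>\lambda)\ge e^{-\lambda}-o(1)$, uniformly in $N$ and $X$. Now
$$\mathbb E\log V=\int_1^\infty\mathbb P(V>\lambda)\,\frac{d\lambda}\lambda-\int_0^1\mathbb P(V\le\lambda)\,\frac{d\lambda}\lambda.$$
Apply Fatou's lemma to the first integral. Apply the reverse Fatou lemma to the second, whose integrand is at most 1. Uniformly in $N$ and $X$, we obtain
$$\mathbb E\log V\ge\int_0^\infty e^{-\lambda}\log\lambda\,d\lambda-o(1)=-\gamma-o(1).$$
Hence
$$(N\kappa_d)^{r/d}\,\mathbb E\operatorname{dist}(x,X)^r=\mathbb EV^{r/d}\ge1+\frac rd\,\mathbb E\log V\ge1-\frac{\gamma r+o(1)}d.$$
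Zador's upper bound $\Gamma(1+r/d)=1-\gamma r/d+O(d^{-2})$ completes the proof. $\square$
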